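\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Averaged and quenched large deviations for RWRE]{Averaged and quenched large deviations\\ for random walks in random environments:\\ equality without condition (T) in dimensions four and higher, inequality in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider nearest-neighbor random walk in a uniformly elliptic i.i.d.\ environment on $\mathbb{Z}^d$. Yilmaz proved that, if $d\geq4$ and Sznitman's condition (T) holds, then the quenched and the averaged rate functions agree near every nonzero velocity at which they vanish. We remove condition (T) by showing that it holds whenever such a velocity exists. We also prove the converse: for $d=2,3$, the conclusion fails for every non-deterministic environment that has such a velocity. In these two dimensions the rate functions differ almost everywhere outside the set on which the averaged one is affine along rays from the origin.
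\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}

Let $d\geq2$ and $U:=\{\pm e_1,\ldots,\pm e_d\}$. An \textit{environment} $\omega=(\omega_x)_{x\in\mathbb{Z}^d}$ assigns to each site a probability vector $\omega_x=(\pi(x,x+z))_{z\in U}$. Its shifts are $(T_y\omega)_x:=\omega_{x+y}$. The law $\mathbb{P}$ of $\omega$ is assumed throughout to satisfy two conditions:
\begin{align}
&\mbox{the vectors $\omega_x$, $x\in\mathbb{Z}^d$, are i.i.d.;}\label{iid}\\
&\mbox{for some $\delta>0$, almost surely $\pi(0,z)\geq\delta$ for all $z\in U$.}\label{ell}
\end{align}
The \textit{random walk in a random environment} (RWRE) is the Markov chain $(X_n)_{n\geq0}$ with transition probabilities $\pi$. When it starts at $x$, its \textit{quenched} law is $P_x^\omega$ and its \textit{averaged} law is $P_x:=\int P_x^\omega\,\mathbb{P}(d\omega)$. The subscript $o$ stands for the origin. The expectations corresponding to $\mathbb{P}$, $P_x^\omega$, $P_x$ are $\mathbb{E}$, $E_x^\omega$, $E_x$. The letter $C$ denotes finite constants whose value may change.

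\subsection{Regeneration times}\label{regen}

Fix a unit vector $\hat u$. Put $\tau_0:=0$, and let $\tau_1<\tau_2<\cdots$ list the times $j\geq1$ such that
$$\langle X_i,\hat u\rangle<\langle X_j,\hat u\rangle\leq\langle X_k,\hat u\rangle\quad\mbox{whenever }i<j<k.$$
Let $\beta:=\inf\{n:\langle X_n-X_0,\hat u\rangle<0\}$. We use the following facts, due to Sznitman and Zerner \cite{SZ}. Suppose that the event $\{\langle X_n,\hat u\rangle\to\infty\}$ has positive $P_o$-probability. Then $P_o(\beta=\infty)>0$. Under $\bar P:=P_o(\,\cdot\,|\,\beta=\infty)$, all $\tau_k$ are finite, and the pieces of the path between consecutive $\tau_k$, translated to the origin, are i.i.d. Conditionally on $\{\langle X_n,\hat u\rangle\to\infty\}$, the time $\tau_1$ is finite and the translated path after it has law $\bar P$.

Sznitman's condition (\textbf{T},$\hat u$) requires that $\langle X_n,\hat u\rangle\to\infty$ almost surely and that $\max_{i\leq\tau_1}|X_i|$ have a finite exponential moment under $P_o$. We say that (\textbf{T}) holds if this is so for some $\hat u$. It implies a law of large numbers with a nonzero velocity \cite{Sz01}. The next criterion combines the results of Berger, Drewitz and Ram\'irez \cite{BDR} and of Guerra and Ram\'irez \cite{GR} with Sznitman's characterization of (\textbf{T}) by exit probabilities of slabs \cite{Sz01,Sz02}.

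\begin{theorem}[Polynomial criterion]\label{poly}
Let $M>15d+5$. Suppose that, for all $b>0$ and all $\hat v$ in a nonempty open subset of the unit sphere,
$$\lim_{L\to\infty}L^MP_o\big(X\mbox{ enters }\{\langle\cdot,\hat v\rangle<-bL\}\mbox{ before }\{\langle\cdot,\hat v\rangle>L\}\big)=0.$$
Then (\textbf{T}) holds.
\end{theorem}

\subsection{Previous results on the two rate functions}

Varadhan \cite{Var} proved that $X_n/n$ satisfies the large deviation principle (LDP) under $P_o^\omega$, for $\mathbb{P}$-a.e.\ $\omega$, and under $P_o$. The rate functions $I_q$ and $I_a$ are deterministic and convex, and $I_a\leq I_q$. Both are finite exactly on the unit $\ell^1$-ball $\mathcal{D}$, where they are continuous. They have the same zero set $\mathcal{N}$, which is a point or a segment containing the origin. Varadhan also showed that
\begin{equation}\label{origin}
I_q(0)=I_a(0)=-\log\ \inf_{\theta\in\mathbb{R}^d}\ \mathrm{ess\,sup}_{\mathbb{P}}\sum_{z\in U}\pi(0,z)\mathrm{e}^{\langle\theta,z\rangle}.
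\end{equation}
Our subject is the closed set $\mathcal{E}:=\{\xi\in\mathcal{D}:I_q(\xi)=I_a(\xi)\}$.

\begin{theorem}[Yilmaz \cite{Y11}]\label{yilmaz}
If $d\geq4$ and (\textbf{T}) holds, then every nonzero point of $\mathcal{N}$ is an interior point of $\mathcal{E}$.
\end{theorem}

As noted in \cite{GR}, the hypothesis can be replaced by the polynomial one of Theorem \ref{poly}. Guerra \cite{Gue} lowered the required rate of decay to $o(L^{1-d})$. Bazaes, Mukherjee, Ram\'irez and Saglietti \cite{BMRS} assume small disorder instead of transience: for $d\geq4$, a given compact subset of $\mathrm{int}\,\mathcal{D}\setminus\{0\}$ lies in $\mathcal{E}$ once the environment is close enough to a deterministic one.

Whether Theorem \ref{yilmaz} extends to $d=2,3$ was asked in \cite{Y11}. Yilmaz and Zeitouni \cite{YZ} showed that it fails for a particular class of walks. These are small, transversally isotropic perturbations of a walk with a drift, and their transition probabilities along the drift are deterministic.

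\subsection{The main results}

We show that Theorem \ref{yilmaz} needs no hypothesis other than the one on the dimension.

\begin{theorem}\label{main}
Assume $d\geq4$, (\ref{iid}) and (\ref{ell}). Then $I_q=I_a$ on a neighborhood of every nonzero velocity at which these functions vanish.
\end{theorem}

This follows from Theorem \ref{yilmaz} and the next statement.

\begin{theorem}\label{Tthm}
Assume $d\geq4$, (\ref{iid}) and (\ref{ell}). The following are equivalent:
$$\mbox{(i) }\mathcal{N}\neq\{0\};\qquad\mbox{(ii) }P_o(X_n/n\to0)<1;\qquad\mbox{(iii) (\textbf{T}) holds.}$$
\end{theorem}

To state the converse, introduce the closed set
$$\mathcal{F}:=\{\xi\in\mathcal{D}:I_a\mbox{ is affine on the segment }[0,\xi]\}.$$

\begin{theorem}\label{low}
Assume $d\in\{2,3\}$, (\ref{iid}) and (\ref{ell}), and suppose that $\mathbb{P}$ is not a point mass.
\begin{itemize}
\item[(a)] $I_a<I_q$ at Lebesgue-almost every point of $\mathcal{D}\setminus\mathcal{F}$.
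\item[(b)] If $\mathcal{N}\neq\{0\}$, then the point of $\mathcal{N}$ farthest from the origin is not an interior point of $\mathcal{E}$.
\end{itemize}
\end{theorem}

Thus, for any non-deterministic environment with $\mathcal{N}\neq\{0\}$, the conclusion of Theorem \ref{yilmaz} holds \textit{if and only if} $d\geq4$.

\medskip
\noindent\textbf{Some remarks.}
\begin{itemize}
\item[1.] By Theorem \ref{Tthm}, the detailed description of the equality region in Theorem 5 of \cite{Y11} is also valid whenever $d\geq4$ and $\mathcal{N}\neq\{0\}$.
\item[2.] Two recent preprints of OpenAI \cite{OAI1,OAI2} show that, for $d\geq3$, directional transience with positive probability implies a nonzero velocity. Granting this, (\textbf{T}) is equivalent to directional transience when $d\geq4$. Condition (\textbf{T}) is not part of the main theorem of \cite{OAI1}. However, the central estimate of that paper, a superpolynomial bound on the lower tail of quenched crossing probabilities, is of the same nature as Proposition \ref{resample} below. It may well give another route to (\textbf{T}), including for $d=2,3$. Our proofs do not use \cite{OAI1,OAI2}.
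\item[3.] Theorem \ref{low} requires no transience, symmetry or small disorder. If the local drift is uniformly positive in some direction, then $I_a$ is strictly convex near the limiting velocity \cite{PZ,Y10}. In that case $I_a<I_q$ almost everywhere near it.
\item[4.] Along the way we show, for every $d\geq2$, that the convex conjugate of $I_a$ is analytic wherever it exceeds its minimum. In \cite{PZ,Y10}, analyticity is obtained for small tilts and under (\textbf{T}).
\item[5.] Two questions are not settled here. For $d\geq4$, we prove nothing about equality near the origin, and Theorem \ref{main} is empty when $\mathcal{N}=\{0\}$. For $d=2,3$, we do not compare the rate functions on $\mathcal{F}$.
\end{itemize}

\section{Proof of the main result}

\subsection{Outline}

It suffices to prove Theorem \ref{Tthm}, and the substance of it is (i)$\Rightarrow$(iii). In Subsection \ref{speed}, a nonzero point of $\mathcal{N}$ is shown to force positive speed with positive probability. In Subsection \ref{green}, we deduce that an averaged Green's function is square summable; this is the only use of $d\geq4$. A resampling estimate, proved in Section \ref{resampling}, then shows that the quenched probability of ballistic escape is very unlikely to be small. In Subsection \ref{verify}, this yields the hypothesis of Theorem \ref{poly}.

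In this section, regeneration times and $\beta$ refer to $\hat u=e_1$. The \textit{level} of $x$ is $\langle x,e_1\rangle$, and $H_k$ is the hitting time of level $k$. We will use an elementary comparison twice.

\begin{lemma}\label{compare}
Let $\omega$ and $\omega'$ obey the bound in (\ref{ell}) at all sites and agree outside $S\subset\mathbb{Z}^d$. If the walk makes at most $K$ steps from sites of $S$ on the event $B$, then $P_x^{\omega'}(B)\leq\delta^{-K}P_x^\omega(B)$. The same holds for the walk stopped at a stopping time.
\end{lemma}

\begin{proof}
Each step from $S$ changes the probability of a finite path by a factor of at most $1/\delta$. So the restriction of $P_x^{\omega'}$ to the paths with at most $K$ such steps is dominated by $\delta^{-K}P_x^\omega$ on cylinder events, and hence on all events.
\end{proof}

\subsection{From a zero of the rate function to positive speed}\label{speed}

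The next lemma is close to Varadhan's analysis of $\mathcal{N}$ in \cite{Var}. We give a direct proof.

\begin{lemma}\label{zero}
If $I_a(\xi)=0$ and $\langle\xi,e_1\rangle>0$, then $P_o(\liminf_n\langle X_n,e_1\rangle/n>0)>0$.
\end{lemma}

\begin{proof}
Take an integer $a>1/\langle\xi,e_1\rangle$. By the LDP,
\begin{equation}\label{subexp}
P_o(H_n\leq an)=\mathrm{e}^{-o(n)}.
\end{equation}
Put $t_k:=H_{k+1}-H_k$. For integers $1\leq r<m$, call a level $k\geq0$ \textit{$(r,m)$-good} if $H_k<\infty$ and
$$\mbox{(A) }H_{k+j}-H_k\leq2aj\mbox{ for }1\leq j\leq m,\qquad\mbox{(B) }t_{k+j}\leq j\mbox{ for }r\leq j<m.$$
By (B), the walk stays at levels $\geq k+j/2$ during $[H_{k+j},H_{k+j+1}]$ for $r\leq j<m$. Let $p(r,m)$ be the probability that level $0$ is $(r,m)$-good; it decreases in $m$. If $\inf_mp(r,m)>0$ for some $r$, then with positive probability $\liminf_n\langle X_n,e_1\rangle/n\geq1/(4a)$, and we are done.

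Suppose instead that for every $r$ there is an $m(r)>r$ with $\delta^{-2ar}p(r,m(r))\leq2^{-8}$. Fix $r$ and $m=m(r)$. If $k$ is good, then at most $2ar$ steps between $H_k$ and $H_{k+m}$ are made from levels below $k$. Given the path up to $H_k<\infty$, the environment at levels $\geq k$ has its original law. Resample the lower levels and apply Lemma \ref{compare}. This shows that $k$ is good with conditional probability at most $2^{-8}$. Goodness of $k$ is determined by the path up to $H_{k+m}$. Treating each residue class modulo $m$ separately, we get
\begin{equation}\label{fewgood}
P_o\big(\mbox{at least $n/4$ levels in $[0,n)$ are $(r,m)$-good}\big)\leq m\,2^{n/m+1}\,2^{-8n/(4m)}=2m\,2^{-n/m}.
\end{equation}

Let $J:=20a$, $r_1:=1$, $m_i:=m(r_i)$ and $r_{i+1}:=Jm_i$. Consider a path with $H_n\leq an$. For some $i\leq J$, the $t_k$ with $k<n$ that lie in $(r_i,r_{i+1}]$ have sum at most $an/J=n/20$. We count the levels $k\leq n-m_i$ that are not $(r_i,m_i)$-good.

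Those violating (A) can be covered, greedily from the left, by disjoint intervals $[k,k+j)\subset[0,n)$ with $H_{k+j}-H_k>2aj$. So there are at most $n/2$ of them. The number violating (B) is at most
$$\sum_{k<n}\min(t_k,m_i)\mathbf{1}_{\{t_k>r_i\}}\leq\frac n{20}+m_i\frac{an}{r_{i+1}}=\frac n{10}.$$
Hence, for large $n$, at least $n/4$ levels in $[0,n)$ are $(r_i,m_i)$-good. Summing (\ref{fewgood}) over $i\leq J$ contradicts (\ref{subexp}).
\end{proof}

\subsection{Square summability of the Green's function}\label{green}

For a measurable set $A$ of paths starting at the origin, define
$$g_A(x):=E_o\Big[\sum_{n\geq0}\mathbf{1}_{\{X_n=x\}},\,A\Big].$$

\begin{lemma}\label{l2}
Assume $d\geq4$ and $P_o(\liminf_n\langle X_n,e_1\rangle/n>0)>0$. Then $\bar E[\tau_1]<\infty$ and $g_{\{\beta=\infty\}}\in\ell^2(\mathbb{Z}^d)$.
\end{lemma}

\begin{proof}
The facts in Subsection \ref{regen} apply. Under $\bar P$, the points $Y_k:=X_{\tau_k}$ form a random walk with strictly increasing levels. It visits a given level $n\geq1$ with probability $P_o(H_n<\beta)\geq P_o(\beta=\infty)$. By the renewal theorem, $\bar E[\langle Y_1,e_1\rangle]<\infty$. If $\bar E[\tau_1]$ were infinite, then $\langle X_{\tau_k},e_1\rangle/\tau_k$ would tend to $0$ a.s.\ on $\{\langle X_n,e_1\rangle\to\infty\}$, contrary to the hypothesis.

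Let $u(y):=\sum_{k\geq0}\bar P(Y_k=y)$ and $\rho(x):=\bar E[\sum_{n<\tau_1}\mathbf{1}_{\{X_n=x\}}]$. Then $g_{\{\beta=\infty\}}=P_o(\beta=\infty)\,u*\rho$, and Young's inequality gives
$$\|g_{\{\beta=\infty\}}\|_2\leq\|u\|_2\,\bar E[\tau_1].$$
Now $\|u\|_2^2$ is the expected number of common points of two independent copies of $Y$. Record the difference of their positions at the successive levels visited by both. This is a random walk on $\{0\}\times\mathbb{Z}^{d-1}$ started at $0$, killed if there is no further common level. Its step law charges $\pm e_2,\ldots,\pm e_d$, because $Y_1$ takes each of the values $e_1$ and $e_1\pm e_i$, $i\geq2$, with positive probability. Every genuinely $(d-1)$-dimensional random walk is transient when $d-1\geq3$, with no moment assumption \cite{Spi}. So the expected number of its visits to $0$, which is $\|u\|_2^2$, is finite.
\end{proof}

\subsection{Verification of condition (T)}\label{verify}

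The core of the argument is the following estimate.

\begin{proposition}\label{resample}
Let $A$ be a measurable set of paths with $P_o(A)>0$ and $g_A\in\ell^2(\mathbb{Z}^d)$. For every $M\geq1$, there are a finite set $F\subset\mathbb{Z}^d$ and a constant $C$ such that
$$\mathbb{P}\Big\{\max_{y\in F}P_o^{T_y\omega}(A)\leq t\Big\}\leq Ct^M\quad\mbox{for all }t>0.$$
\end{proposition}

\begin{remark}
The proof of Proposition \ref{resample} is given in Section \ref{resampling}.
\end{remark}

\begin{lemma}\label{lln}
Under the hypotheses of Lemma \ref{l2}, let $\xi_o:=\bar E[X_{\tau_1}]/\bar E[\tau_1]$. For every $\epsilon>0$, the probability $P_o(|X_n-n\xi_o|>2\epsilon n)$ decays faster than any power of $n$.
\end{lemma}

\begin{proof}
Let $A_r:=\{|X_n-n\xi_o|\leq r+\epsilon n\mbox{ for all }n\geq0\}$. Since $\bar E[\tau_1]<\infty$, we have $X_n/n\to\xi_o$ $\bar P$-a.s. So $A:=A_r\cap\{\beta=\infty\}$ has positive probability for some $r$, and $g_A\in\ell^2$ by Lemma \ref{l2}.

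Given $M$, take $F$ from Proposition \ref{resample}. Choose $b$ so that every $y\in F$ can be reached from the origin in at most $b$ steps. A path that does so, and then follows a translate of a path in $A$, lies in $A_{r'}$ with $r':=r+2b$. By (\ref{ell}), the function $\phi(\omega):=P_o^\omega(A_{r'})$ therefore satisfies $\mathbb{P}\{\phi\leq t\}\leq Ct^M$. Hence, outside a set of environments of probability at most $Cn^{d-M/4}$,
\begin{equation}\label{goodenv}
\phi(T_x\omega)\geq n^{-1/4}\quad\mbox{for all }|x|\leq n.
\end{equation}

Define stopping times by $s_0:=0$ and
$$s_{k+1}:=\inf\{i>s_k:|X_i-X_{s_k}-(i-s_k)\xi_o|>r'+\epsilon(i-s_k)\}.$$
Let $q:=\lceil\sqrt n\rceil$. If (\ref{goodenv}) holds, the strong Markov property gives
$$P_o^\omega(s_q\leq n)\leq(1-n^{-1/4})^q\leq\exp\{-n^{1/4}\}.$$
One step changes $X_i-i\xi_o$ by at most $2$. So on $\{s_q>n\}$ we have $|X_n-n\xi_o|\leq\epsilon n+q(r'+2)$, which is at most $2\epsilon n$ for large $n$. Since $M$ is arbitrary, the lemma follows.
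\end{proof}

\begin{proof}[Proof of Theorem \ref{Tthm}]
The implication (iii)$\Rightarrow$(ii) is in \cite{Sz01}. If $\mathcal{N}=\{0\}$, then the LDP and the Borel--Cantelli lemma give $X_n/n\to0$ a.s., so (ii)$\Rightarrow$(i).

Assume (i). After relabeling the coordinate directions, some $\xi\in\mathcal{N}$ has $\langle\xi,e_1\rangle>0$. By Lemma \ref{zero}, Lemma \ref{lln} applies, and $\langle\xi_o,e_1\rangle>0$. For every unit vector $\hat v$ with $\langle\xi_o,\hat v\rangle>0$ and every $b>0$,
$$P_o\Big(\inf_n\langle X_n,\hat v\rangle<-bL\Big)\leq\sum_{n\geq bL}P_o(\langle X_n,\hat v\rangle\leq0).$$
By Lemma \ref{lln}, the right side decays faster than any power of $L$. Theorem \ref{poly} gives (iii).
\end{proof}

\section{The resampling estimate}\label{resampling}

Lower tail bounds for quenched exit probabilities go back to Sznitman \cite{Sz01,Sz02}, who derived them from (\textbf{T}) and its variants. The use of few intersections to compare walks in shared and in independent environments appears in \cite{Ber,BZ}. Proposition \ref{resample} is also akin to the lower tail bounds for directed polymers in the $L^2$ regime \cite{CH}. Our proof tests a single environment with many trial walks, which are made independent by resampling the sites used in earlier trials.

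\begin{proof}[Proof of Proposition \ref{resample}]
Let $p:=P_o(A)$, and fix $\eta>0$ so small that
\begin{equation}\label{eta}
\delta^{16\eta/p^2}\geq\mathrm{e}^{-p/(4M)}.
\end{equation}
Let $\mu$ be the uniform distribution on a finite set $F$, and put $G:=\mu*g_A$. If $g_A=g'+g''$ with $g'$ finitely supported, then $\|G\|_2\leq|F|^{-1/2}\|g'\|_1+\|g''\|_2$. So we can fix $F$ with $\|G\|_2^2\leq\eta$. Write $\psi(\omega):=\max_{y\in F}P_o^{T_y\omega}(A)$.

\smallskip
\noindent\textit{The trials.} Fix $N\geq1$. Let $\omega,\omega^1,\ldots,\omega^N$ be independent with law $\mathbb{P}$, and put $S_0:=\emptyset$. For $j=1,\ldots,N$, let $\tilde\omega^j$ equal $\omega^j$ on $S_{j-1}$ and $\omega$ elsewhere. Using fresh independent randomness, choose $Z_0^j$ with law $\mu$ and run a walk $Z^j$ from there in $\tilde\omega^j$. Define
$$\sigma_j:=\inf\Big\{n\geq0:\sum_{i=0}^nG(Z_i^j)>4\eta/p\Big\},\qquad S_j:=S_{j-1}\cup\{Z_i^j:i<\sigma_j\}.$$
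By construction,
\begin{equation}\label{mass}
\sum_{x\in S_j}G(x)\leq4N\eta/p.
\end{equation}
Let $\mathcal{G}_j$ be generated by the paths $Z^1,\ldots,Z^j$ stopped at $\sigma_1,\ldots,\sigma_j$. We write $\mathbf{P}$ for the joint law of all these objects.

\smallskip
\noindent\textit{Independence.} We claim that $\tilde\omega^j$ has law $\mathbb{P}$ and is independent of $\mathcal{G}_{j-1}$. Take finite sets $D\subset D'$ and an event $B\in\mathcal{G}_{j-1}$, and let $B':=B\cap\{D'\setminus S_{j-1}=D\}$. On $B'$, the first $j-1$ stopped trials never read $\omega$ on $D$. Changing $\omega|_D$ therefore reproduces the same stopped paths. So the indicator of $B'$ depends neither on $\omega|_D$ nor on $\omega^j$. On $B'$, the restriction of $\tilde\omega^j$ to $D'$ consists of $\omega|_D$ and $\omega^j|_{D'\setminus D}$. This collection has the product law and is independent of $B'$. Summing over $D$ proves the claim. Consequently, given $\mathcal{G}_{j-1}$, the path $Z^j$ has law $\sum_y\mu(y)P_y$.

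\smallskip
\noindent\textit{Some trial is likely to succeed.} Let $V_j$ be the number of visits of $Z^j$ to $S_{j-1}$, and put $K:=16N\eta/p^2$. Call trial $j$ \textit{successful} if
$$Z^j-Z^j_0\in A,\qquad\sigma_j=\infty\qquad\mbox{and}\qquad V_j\leq K.$$
This event belongs to $\mathcal{G}_j$. Condition on $\mathcal{G}_{j-1}$. The event $A_j:=\{Z^j-Z_0^j\in A\}$ has probability $p$, and the expected number of visits to $x$ on this event is $G(x)$. Hence the expectation of $\mathbf{1}_{A_j}\sum_iG(Z_i^j)$ is $\|G\|_2^2\leq\eta$. By (\ref{mass}), the expectation of $\mathbf{1}_{A_j}V_j$ is at most $4N\eta/p$. By Markov's inequality, each of $A_j\cap\{\sigma_j<\infty\}$ and $A_j\cap\{V_j>K\}$ has conditional probability at most $p/4$. So trial $j$ succeeds with conditional probability at least $p/2$, and
\begin{equation}\label{nosuccess}
\mathbf{P}(\mbox{no trial succeeds})\leq\mathrm{e}^{-pN/2}.
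\end{equation}

\smallskip
\noindent\textit{Success is unlikely when $\psi$ is small.} Condition instead on $\omega,\omega^1,\ldots,\omega^j$, the earlier trials and $Z_0^j$. Then $Z^j$ is a Markov chain in an environment that agrees with $\omega$ outside $S_{j-1}$. By Lemma \ref{compare}, it succeeds with probability at most $\delta^{-K}\psi(\omega)$. Thus
$$\mathbf{P}(\mbox{some trial succeeds}\,|\,\omega)\leq N\delta^{-K}\psi(\omega).$$
This is at most $1/2$ on $\{\psi\leq\delta^K/(2N)\}$. By (\ref{nosuccess}), that event has probability at most $2\mathrm{e}^{-pN/2}$. By (\ref{eta}), $\delta^K/(2N)\geq\mathrm{e}^{-pN/(2M)}$ for large $N$. Therefore $\mathbb{P}\{\psi\leq\mathrm{e}^{-pN/(2M)}\}\leq2\mathrm{e}^{-pN/2}$ for all large $N$, which implies the proposition.
\end{proof}

\section{Proof of the converse}

\subsection{Outline}

By Varadhan's lemma, the limits
$$\Lambda_q(\theta):=\lim_{n\to\infty}\frac1n\log E_o^\omega\big[\mathrm{e}^{\langle\theta,X_n\rangle}\big],\qquad\Lambda_a(\theta):=\lim_{n\to\infty}\frac1n\log E_o\big[\mathrm{e}^{\langle\theta,X_n\rangle}\big]$$
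exist and are the convex conjugates of $I_q$ and $I_a$. Put
$$\lambda_o:=\min\Lambda_a=-I_a(0),\qquad\mathcal{C}:=\{\theta:\Lambda_a(\theta)>\lambda_o\}.$$
The set $\mathcal{C}$ is open and connected, being the complement of a compact convex set in dimension $d\geq2$.

In Subsection \ref{renewal}, we build a renewal structure with exponential tails at every $\theta\in\mathcal{C}$. In Subsection \ref{response}, we use it to define a function $\chi$ that measures how the tilted path biases the environment it visits. A fractional moment estimate, proved in Section \ref{fractional}, shows that $\Lambda_q<\Lambda_a$ wherever $\chi\neq0$, provided $d\leq3$. A correlation condition of this kind is the obstacle in \cite{YZ}. We overcome it by showing that $\chi$ is analytic on all of $\mathcal{C}$, so that it suffices to evaluate it at large tilts.

\subsection{A renewal structure for tilted paths}\label{renewal}

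Here $d\geq2$ is arbitrary. Decompositions into irreducible bridges are standard in Ornstein--Zernike theory; see \cite{Flu,IV} for random walks in random potentials.

By (\ref{ell}), the infimum in (\ref{origin}) is attained at some $\theta_o$. Thus $\sum_z\pi(0,z)\mathrm{e}^{\langle\theta_o,z\rangle}\leq\mathrm{e}^{\lambda_o}$ almost surely. Fix $\theta\in\mathcal{C}$ and let $\lambda:=\Lambda_a(\theta)$. Call $\ell\in\mathbb{Z}^d\setminus\{0\}$ \textit{admissible} if, for some $s>0$,
$$\kappa:=\lambda-\lambda_o-|\theta-\theta_o-s\ell|>0.$$
Admissible vectors exist because rational directions are dense. Fix one, together with $s$. From now on the \textit{level} of $x$ is the integer $h(x):=\langle x,\ell\rangle$, and $a:=\max_{z\in U}h(z)$.

A nearest-neighbor path $\gamma=(x_0,\ldots,x_t)$ has length $|\gamma|:=t$, displacement $D(\gamma):=x_t-x_0$, width $w(\gamma):=h(D(\gamma))$ and departure set $R(\gamma):=\{x_0,\ldots,x_{t-1}\}$. Its quenched and averaged weights are
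$$W^\omega(\gamma):=\mathrm{e}^{\langle\theta,D(\gamma)\rangle-\lambda|\gamma|}\prod_{i=1}^t\pi(x_{i-1},x_i),\qquad W(\gamma):=\mathbb{E}[W^\omega(\gamma)].$$
Write $\theta=\theta_o+s\ell+(\theta-\theta_o-s\ell)$. For almost every $\omega$ and all $x,t,b$, we obtain
\begin{equation}\label{kill}
\sum_{\gamma:\ x_0=x,\ |\gamma|=t,\ w(\gamma)\leq b}W^\omega(\gamma)\leq\mathrm{e}^{sb-\kappa t}.
\end{equation}
In particular, if $h(y-x)\leq a$, then the paths from $x$ to $y$ have total quenched weight at most
\begin{equation}\label{connector}
k(y-x):=C\mathrm{e}^{-\kappa|y-x|}.
\end{equation}

Call $\gamma$ a \textit{bridge} if $t\geq1$ and $h(x_0)\leq h(x_i)<h(x_t)$ for all $i<t$. A \textit{cut} of a bridge is a time that splits it into two bridges, and a bridge without cuts is \textit{irreducible}. Every bridge factors uniquely into irreducible ones. The departure sets of the factors are disjoint, so $W$ is multiplicative over them. Let $\mathcal{I}$ be the set of irreducible bridges starting at the origin.

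\begin{lemma}\label{gap}
We have $\sum_{\gamma\in\mathcal{I}}W(\gamma)=1$, and $\sum_{\gamma\in\mathcal{I}}W(\gamma)\mathrm{e}^{c|\gamma|}<\infty$ for some $c>0$.
\end{lemma}

\begin{proof}
Let $\Psi(\lambda')$ be the total weight of $\mathcal{I}$ when $\lambda$ is replaced by $\lambda'$. If $\lambda'>\lambda$, then the total weight of all paths from the origin is finite, so $\sum_j\Psi(\lambda')^j<\infty$. By monotone convergence, $\Psi(\lambda)\leq1$. It follows that the bridges from the origin of any given width have total weight at most $1$, this weight being a renewal probability.

\smallskip
\noindent\textit{Exponential tail of the width.} Let $q_n$ be the total weight of the $\gamma\in\mathcal{I}$ with $w(\gamma)=n$. Take such a $\gamma=(x_0,\ldots,x_T)$. There are at least $n/a-2$ times $t_1>0$ at which the level is a strict running maximum and is at most $n-a$. Fix one of them. Consider the longest final stretch of $\gamma$ whose levels are all at least $h(x_{t_1})$. It contains the time $T-1$. Let $t_2$ be the first time at which the level is minimal on this stretch. Then
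$$t_1\leq t_2<T\quad\mbox{and}\quad0\leq h(x_{t_2})-h(x_{t_1})\leq a.$$
The times $t_1$ and $t_2$ split $\gamma$ into a bridge $\gamma^-$, a path $\gamma^0$ of length $t:=t_2-t_1$, and a bridge $\gamma^+$. The departure sets of $\gamma^-$ and $\gamma^+$ are disjoint.

The levels of $\gamma^0$ are within $at$ of the level of either of its endpoints. A cut of $\gamma^-$ at a level $\leq h(x_{t_1})-at$ would thus be a cut of $\gamma$. So would a cut of $\gamma^+$ at a level $>h(x_{t_2})+at$. Hence $\gamma^-$ is an irreducible bridge followed by a bridge of width at most $at$. Likewise, $\gamma^+$ is a bridge of width at most $at$ followed by an irreducible bridge. In both cases the short bridge may be absent. The two irreducible bridges have widths at most $n$, and these widths add up to at least $n-2at-a$.

Given $t$, there are at most $(2t+1)^d$ values of $D(\gamma^0)$. For each of them, bound the sum over $\gamma^0$ by (\ref{kill}), and then average over $\omega$. With $\varphi_N(u):=\sum_{n\leq N}q_nu^n$ and $u\geq1$, this gives
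$$\sum_{n\leq N}\Big(\frac na-2\Big)q_nu^n\leq\varphi_N(u)^2\sum_{t\geq0}(2t+1)^d(at+1)^2\,\mathrm{e}^{sa-\kappa t}\,u^{2at+a}.$$
Therefore $\varphi_N'\leq2a\varphi_N+C\varphi_N^2$ on $[1,\mathrm{e}^{\kappa/(4a)}]$, with $C$ independent of $N$. Since $\varphi_N(1)\leq1$, there is a $u_1>1$ with $\varphi_N(u_1)\leq2$ for all $N$. Thus $\sum_nq_nu_1^n\leq2$.

\smallskip
\noindent\textit{Exponential tail of the length.} By (\ref{kill}), the paths of length $t$ and width at most $\kappa t/(2s)$ have total weight at most $\mathrm{e}^{-\kappa t/2}$. All other paths satisfy $|\gamma|\leq2s\,w(\gamma)/\kappa$. Together with the bound on the width, this proves the second assertion.

\smallskip
\noindent\textit{Total weight.} Suppose $\Psi(\lambda)<1$. By the second assertion, $\Psi(\lambda')<1$ for some $\lambda'\in(\lambda-\kappa,\lambda)$. Use weights with $\lambda'$ in place of $\lambda$. The bridges from the origin then have finite total weight, and (\ref{kill}) and (\ref{connector}) hold with a smaller $\kappa>0$.

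Split an arbitrary path at the first time its level is maximal, and at a time of minimal level up to then. The middle piece is a bridge or is trivial, and the two outer pieces have width at most $0$. Bound the first piece by (\ref{connector}) and the last by (\ref{kill}). We find that $\sum_t\mathrm{e}^{-\lambda't}E_o[\mathrm{e}^{\langle\theta,X_t\rangle}]<\infty$. This contradicts $\lambda'<\Lambda_a(\theta)$.
\end{proof}

Let $\hat P$ be the law of an i.i.d.\ sequence $\gamma_1,\gamma_2,\ldots$ in $\mathcal{I}$ with distribution $W$, and let $\hat E$ be its expectation.

\subsection{The response of the environment to the tilt}\label{response}

Suppose that $\mathbb{P}$ is not a point mass. Fix $z_*\in U$ such that $\pi(0,z_*)$ is not a.s.\ constant, and put $f(\omega_x):=\pi(x,x+z_*)-\mathbb{E}[\pi(0,z_*)]$. For a path $\gamma$, define
$$f_\gamma(x):=\frac{\mathbb{E}[W^\omega(\gamma)f(\omega_x)]}{W(\gamma)},\qquad\Phi(\gamma):=\sum_xf_\gamma(x).$$
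Note that $|f_\gamma|\leq1$, and that $f_\gamma$ vanishes outside $R(\gamma)$.

\begin{lemma}\label{chi}
The ratio $\chi(\theta):=\hat E[\Phi(\gamma_1)]/\hat E[|\gamma_1|]$ does not depend on the admissible vector. Both $\Lambda_a$ and $\chi$ are real analytic on $\mathcal{C}$, and $\chi$ is not identically zero.
\end{lemma}

\begin{proof}
For $|\epsilon|<1$, let $\mathbb{P}^\epsilon$ be the i.i.d.\ law whose one-site marginal has density $1+\epsilon f$ with respect to that of $\mathbb{P}$. It has the same $\theta_o$ and $\lambda_o$. Its averaged logarithmic moment generating function satisfies
$$|\Lambda_a^\epsilon(\theta')-\Lambda_a(\theta)|\leq|\theta'-\theta|-\log(1-|\epsilon|).$$
So $\ell$ remains admissible for $(\theta',\epsilon)$ near $(\theta,0)$. By Lemma \ref{gap}, $\lambda'=\Lambda_a^\epsilon(\theta')$ solves
$$\sum_{\gamma\in\mathcal{I}}\mathrm{e}^{\langle\theta'-\theta,D(\gamma)\rangle-(\lambda'-\lambda)|\gamma|}\,\mathbb{E}\Big[W^\omega(\gamma)\prod_{x\in R(\gamma)}(1+\epsilon f(\omega_x))\Big]=1.$$
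By the same lemma, the series converges uniformly for $(\theta',\lambda',\epsilon)$ in a complex neighborhood of $(\theta,\lambda,0)$. At that point its derivatives in $\lambda'$ and $\epsilon$ are $-\hat E[|\gamma_1|]$ and $\hat E[\Phi(\gamma_1)]$. By the implicit function theorem, $\Lambda_a^\epsilon(\theta')$ is jointly analytic near $(\theta,0)$, and $\chi(\theta)=\partial_\epsilon\Lambda_a^\epsilon(\theta)|_{\epsilon=0}$. This proves all but the last assertion.

Now take $\theta=uz_*$ with $u\to\infty$. Then $u+\log\delta\leq\lambda\leq u$. For large $u$, we have $\theta\in\mathcal{C}$ and $\ell=z_*$ is admissible. The one-step bridge contributes $\mathrm{e}^{u-\lambda}\mathrm{Var}(\pi(0,z_*))\geq\mathrm{Var}(\pi(0,z_*))>0$ to $\hat E[\Phi(\gamma_1)]$.

Any other $\gamma\in\mathcal{I}$ has $j:=|\gamma|-w(\gamma)\geq1$. Having no cuts, it crosses between levels $i-1$ and $i$ at least three times for each $1\leq i<w(\gamma)$. So $j\geq2(w(\gamma)-1)$, and therefore $|\gamma|\leq3j$. Also $W(\gamma)\leq\delta^{-w(\gamma)}\mathrm{e}^{-\lambda j}$. These bridges together contribute at most $\sum_{j\geq1}C^j\mathrm{e}^{-\lambda j}$ in absolute value, which tends to $0$. Hence $\chi(uz_*)>0$ for large $u$.
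\end{proof}

\subsection{Inequality of the rate functions}

\begin{proposition}\label{strict}
If $d\in\{2,3\}$, $\theta\in\mathcal{C}$ and $\chi(\theta)\neq0$, then $\Lambda_q(\theta)<\Lambda_a(\theta)$.
\end{proposition}

\begin{remark}
The proof of Proposition \ref{strict} is given in Section \ref{fractional}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{low}]
(a) Let $\xi\in\mathcal{E}\setminus\mathcal{F}$ be an interior point of $\mathcal{D}$. Let $\theta$ be a subgradient of $I_a$ at $\xi$, so that $I_a(\xi)=\langle\theta,\xi\rangle-\Lambda_a(\theta)$. If $\Lambda_a(\theta)=\lambda_o$, then the affine minorant $\langle\theta,\cdot\rangle-\Lambda_a(\theta)$ of $I_a$ touches it at both $0$ and $\xi$. This is impossible since $\xi\notin\mathcal{F}$. So $\theta\in\mathcal{C}$ and $\xi=\nabla\Lambda_a(\theta)$. Moreover,
$$\Lambda_q(\theta)\geq\langle\theta,\xi\rangle-I_q(\xi)=\Lambda_a(\theta),$$
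and Proposition \ref{strict} gives $\chi(\theta)=0$. By Lemma \ref{chi} and the connectedness of $\mathcal{C}$, the zero set of $\chi$ is Lebesgue-null. So is its image under the smooth map $\nabla\Lambda_a$.

(b) Let $\xi_*$ be the point in question. We may assume that it is interior to $\mathcal{D}$. For $t>1$ close to $1$, the function $I_a$ is nonnegative on $[0,t\xi_*]$, vanishes at the interior point $\xi_*$, and is positive at $t\xi_*$. So $t\xi_*\notin\mathcal{F}$. Since $\mathcal{F}$ is closed, every neighborhood of $\xi_*$ contains a nonempty open subset of $\mathcal{D}\setminus\mathcal{F}$. Now apply (a).
\end{proof}

\section{The fractional moment estimate}\label{fractional}

We use coarse graining and a quadratic test statistic. This method is due to Lacoin \cite{Lac}, and it was adapted to RWRE in \cite{YZ} and to random potentials in \cite{Zyg}. We take the statistic to be positive semidefinite, which lets us handle a bias $f_\gamma$ of varying sign.

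Fix $\theta$ as in Proposition \ref{strict}, and keep the notation of Subsections \ref{renewal} and \ref{response}. Let $m:=4^J>a$. Constants do not depend on $J$ unless indicated.

\subsection{Reduction to one slab}

Let $\zeta:\mathbb{R}^d\to\mathbb{R}^{d-1}$ be a linear map whose kernel is spanned by $\hat E[D(\gamma_1)]$. Since $\hat E[w(\gamma_1)]>0$, the map $(h,\zeta)$ is a linear isomorphism. Partition $\mathbb{Z}^d$ into \textit{columns} according to the value of $\lfloor\zeta(x)/\sqrt m\rfloor\in\mathbb{Z}^{d-1}$. For a measure $\mu$ on $\mathbb{Z}^d$, put
$$\|\mu\|:=\sum_{\mathrm{columns}\ S}\mu(S)^{1/2}.$$
This functional is subadditive and homogeneous of degree $1/2$, and it dominates $\mu(\mathbb{Z}^d)^{1/2}$. A translate of a column meets at most $2^{d-1}$ columns. So, with $k$ as in (\ref{connector}),
$$\|\mu*k\|\leq C_1\|\mu\|,\qquad C_1:=2^{d-1}\sum_yk(y)^{1/2}<\infty.$$

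For $i\geq0$, let $B_i(x,y)$ be the total quenched weight of the bridges $\gamma$ from $x$ to $y$ such that
$$im\leq h(x)<im+a,\qquad R(\gamma)\subset\{h<(i+1)m\},\qquad h(y)\geq(i+1)m.$$
The kernel $B_i$ depends only on the environment in the slab $\{im\leq h<(i+1)m\}$. Let $\rho_m$ be the supremum of $\mathbb{E}\|\mu B_i\|$ over all $i\geq0$ and all probability measures $\mu$ carried by a single column.

\begin{lemma}\label{slab}
$\rho_m\to0$ as $J\to\infty$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{strict}, assuming Lemma \ref{slab}]
Fix $m$ with $C_1\rho_m\leq\mathrm{e}^{-2}$. Let $Z_n$ be the total quenched weight of the finite paths from the origin whose maximal level lies in $[nm,(n+1)m)$.

Take such a path and an $i<n$. Let $t_i''$ be the first time at which the level is at least $(i+1)m$. Consider the longest stretch ending at $t_i''$ on which the level is at least $im$, and let $t_i'$ be the first time at which the level is minimal on it. The piece $[t_i',t_i'']$ is a bridge counted by $B_i$. The pieces $[0,t_0']$ and $[t_{i-1}'',t_i']$ have width at most $a$, and the remaining final piece has width at most $m$. By (\ref{kill}) and (\ref{connector}), $Z_n\leq C(m)\mu_n(\mathbb{Z}^d)$, where $\mu_0$ is the unit mass at the origin and $\mu_{i+1}:=(\mu_i*k)B_i$.

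The kernel $B_i$ is independent of $\mu_i$. Decomposing $\mu_i*k$ into columns gives $\mathbb{E}\|\mu_{i+1}\|\leq C_1\rho_m\mathbb{E}\|\mu_i\|$. Hence $\mathbb{E}[Z_n^{1/2}]\leq C(m)^{1/2}\mathrm{e}^{-2n}$. By the Borel--Cantelli lemma, almost surely $Z_n\leq\mathrm{e}^{-n}$ for all large $n$.

Finally, separate the paths of length $t$ according to whether their maximal level exceeds $\kappa t/(2s)$. By (\ref{kill}),
$$\mathrm{e}^{-\lambda t}E_o^\omega\big[\mathrm{e}^{\langle\theta,X_t\rangle}\big]\leq\mathrm{e}^{-\kappa t/2}+\sum_{n\geq\kappa t/(2sm)-1}Z_n.$$
The right side decays exponentially in $t$, so $\Lambda_q(\theta)<\lambda$.
\end{proof}

\subsection{Proof of Lemma \ref{slab}}

Fix $i$ and a probability measure $\mu$ carried by one column. We may assume that $\mu$ is carried by the levels in $[im,im+a)$. All estimates below are uniform in $i$ and $\mu$.

\smallskip
\noindent\textit{Step 1: planting a path.} Choose a starting point with law $\mu$, and concatenate $\gamma_1,\gamma_2,\ldots$ from it. Let $\nu\leq m$ be the first index whose endpoint has level at least $(i+1)m$. Let $\Gamma$ be the concatenation of the first $\nu$ bridges. Extend $\hat P$ by giving $\omega$ the conditional law $W^\omega(\Gamma)\mathbb{P}(d\omega)/W(\Gamma)$.

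Since $W^\omega(\Gamma)$ is a product over sites, the $\omega_x$ are independent given $\Gamma$. They have their original law outside $R(\Gamma)$, and $f(\omega_x)$ has conditional mean $f_\Gamma(x)$. By unique factorization, a bridge $\gamma$ counted by $B_i(x,\cdot)$ satisfies $\hat P(\Gamma=\gamma)=\mu(x)W(\gamma)$. So, for every $S\subset\mathbb{Z}^d$ and every set $A$ of environments,
\begin{equation}\label{plant}
\mathbb{E}[\mu B_i(S),A]\leq\hat P(\Gamma\mbox{ ends in }S,\ \omega\in A).
\end{equation}

For a concatenation of $r$ of the $\gamma_j$, let $w_r$ be its width, and let $O_r$ be the maximal distance of $\zeta$ from its initial value. The increments $\zeta(D(\gamma_j))$ are centered. Lemma \ref{gap} and the Doob and Marcinkiewicz--Zygmund inequalities give
\begin{equation}\label{moments}
\hat E[w_r^2]\leq Cr^2,\qquad\hat E[O_r^8]\leq Cr^4.
\end{equation}
By (\ref{plant}) and (\ref{moments}), a column $S$ whose index is at distance $n$ from that of the column of $\mu$ has $\mathbb{E}[\mu B_i(S)^{1/2}]\leq C(1+n)^{-4}$. This is summable over $\mathbb{Z}^{d-1}$. It therefore suffices to show that $\mathbb{E}[Z^{1/2}]\to0$ for $Z:=\mu B_i(\mathbb{Z}^d)$.

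Since $\mathbb{E}[Z]\leq1$, the Cauchy--Schwarz inequality and (\ref{plant}) give
$$\mathbb{E}[Z^{1/2}]\leq\mathbb{P}(A)^{1/2}+\hat P(\omega\notin A)^{1/2}.$$
It remains to find a set $A$ with $\mathbb{P}(A)\to0$ and $\hat P(\omega\in A)\to1$.

\smallskip
\noindent\textit{Step 2: the statistic.} Let $\mathcal{T}$ be the set of sites with level in $[im,(i+2)m)$ whose $\zeta$-value is within $J^{1/8}\sqrt m$ of that of some point of the column of $\mu$. For $r\in\{4,4^2,\ldots,4^J\}$, partition $\mathbb{Z}^d$ into \textit{$r$-cells} according to the value of $(\lfloor h/r\rfloor,\lfloor\zeta/\sqrt r\rfloor)$. These partitions are nested. Because $d\leq3$, an $r$-cell has at most $Cr^2$ sites, and $|\mathcal{T}|\leq CJ^{1/4}m^2$. For $x,y\in\mathcal{T}$, define
$$V(x,y):=\sum_r\frac1r\mathbf{1}\{x\mbox{ and }y\mbox{ lie in the same $r$-cell}\}.$$
This matrix is positive semidefinite and has $V(x,x)\leq1$. Its row sums, and hence its operator norm, are at most $Cm$. If the smallest cell containing $x$ and $y$ has scale $r$, then $V(x,y)\leq2/r$. So $\sum_yV(x,y)^2\leq CJ$, and $\sum_{x,y}V(x,y)^2\leq CJ^{5/4}m^2$.

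Let $Q:=\langle\eta,V\eta\rangle$, where $\eta_x:=f(\omega_x)$ for $x\in\mathcal{T}$. Consider any law under which the $\eta_x$ are independent, with mean vector $\bar\eta$, and put $\Sigma:=\langle\bar\eta,V\bar\eta\rangle$. Under this law, $Q$ has mean $\Sigma+\sum_xV(x,x)\mathrm{Var}(\eta_x)$. Expanding around $\bar\eta$ and using $|\eta_x|\leq1$, we get
\begin{equation}\label{variance}
\mathrm{Var}(Q)\leq C\sum_{x,y}V(x,y)^2+C|V\bar\eta|^2\leq CJ^{5/4}m^2+Cm\Sigma.
\end{equation}
Let $A:=\{Q-\mathbb{E}[Q]\geq J^{3/4}m\}$. Under $\mathbb{P}$ we have $\bar\eta=0$, so $\mathbb{P}(A)\leq CJ^{-1/4}$.

Under $\hat P(\,\cdot\,|\,\Gamma)$ we have $\bar\eta=f_\Gamma$ on $\mathcal{T}$, and the mean of $Q$ is at least $\mathbb{E}[Q]+\Sigma-|\Gamma|$. Suppose that
\begin{equation}\label{signal}
|\Gamma|\leq J^{1/2}m\quad\mbox{and}\quad\Sigma\geq J^{7/8}m.
\end{equation}
For large $J$, this mean then exceeds the threshold in $A$ by at least $\Sigma/2$. By (\ref{variance}) and Chebyshev's inequality, $\hat P(\omega\notin A\,|\,\Gamma)\leq CJ^{-1/2}$.

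\smallskip
\noindent\textit{Step 3: the size of the signal.} We show that (\ref{signal}) holds with $\hat P$-probability tending to $1$. Its first part follows from $\hat E[|\Gamma|]\leq Cm$. By (\ref{moments}) and the exponential tail of the widths, $R(\Gamma)\subset\mathcal{T}$ with probability tending to $1$.

Let $N_r$ be the number of $r$-cells that meet $R(\Gamma)$. On $\{R(\Gamma)\subset\mathcal{T}\}$, two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{cs}
\Sigma=\sum_r\frac1r\sum_{r\mbox{\scriptsize-cells }S}\Big(\sum_{x\in S}f_\Gamma(x)\Big)^2\geq\Phi(\Gamma)^2\sum_r\frac1{rN_r}\geq\frac{\Phi(\Gamma)^2J^2}{\sum_rrN_r}.
\end{equation}
The factors of $\Gamma$ have disjoint departure sets, so $\Phi(\Gamma)=\sum_{j\leq\nu}\Phi(\gamma_j)$. By the law of large numbers, $\Phi(\Gamma)/m$ converges in probability to $\hat E[\Phi(\gamma_1)]/\hat E[w(\gamma_1)]$. This limit is nonzero because $\chi(\theta)\neq0$.

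To bound $N_r$, split $\gamma_1,\ldots,\gamma_m$ into $m/r$ consecutive groups of $r$ bridges. A group meets at most $C(1+w_r/r)(1+O_r/\sqrt r)^2$ cells of scale $r$, and this has bounded expectation by (\ref{moments}). Hence $\hat E[\sum_rrN_r]\leq CJm$. So $\sum_rrN_r\leq J^{17/16}m$ with probability tending to $1$.

By (\ref{cs}), there is a $c>0$ such that $\Sigma\geq cJ^{15/16}m$ with probability tending to $1$. This establishes (\ref{signal}) and completes the proof of Lemma \ref{slab}.\qed

\end{document}
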